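\documentclass[oneside]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
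\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}
\title[Simple CM abelian varieties of large dimension]{Endomorphism rings of simple CM abelian varieties of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the discriminant of the endomorphism ring of a geometrically simple abelian variety with complex multiplication uniformly in the dimension $g$. Over $\Q$ the root discriminant is $O(g^{5+\eps})$, and over number fields of any fixed degree it is still polynomial in $g$. It follows that the logarithm of the largest discriminant has exact order $g\log g$. This determines the rate of growth in this case of Coleman's conjecture. The key step is a period theorem for simple abelian varieties with a constant polynomial in $g$. We then combine it with the results of Colmez on Faltings heights and with the averaged Colmez formula.
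\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix integers $g,d\geq 1$, and let $A$ run over the abelian varieties of dimension $g$ defined over number fields of degree $d$. A conjecture that goes under the name of Coleman (see \cite{BFGR06}) predicts that the ring $\End(A_\Qbar)$ takes only finitely many values up to isomorphism. For varieties with complex multiplication (CM), Orr and Skorobogatov deduced it from Tsimerman's lower bound for Galois orbits.

\begin{theorem}[\cite{Tsi18}, \cite{OS18}]\label{theorem: OS}
For fixed $g$ and $d$, the CM abelian varieties of dimension $g$ defined over number fields of degree at most $d$ fall into finitely many $\Qbar$-isomorphism classes.
\end{theorem}

This article is about the way in which that finite set grows with $g$. We consider the case in which $A$ has CM and is geometrically simple, so that $\End(A_\Qbar)$ is an order in a CM field $K$ of degree $2g$. We write
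$$
\delta(A)=|\disc \End(A_\Qbar)|^{1/2g}
$$
for its root discriminant. Let $\Delta(g,d)$ be the largest value of $|\disc\End(A_\Qbar)|$ among all such $A$ of dimension at most $g$ over fields of degree at most $d$.

Let us review what is known about $\Delta(g,d)$. One has $\Delta(1,1)=163$, and the principally polarized CM surfaces over $\Q$ have been classified (see \cite{MU01}, \cite{BS17}, and \cite{KS23}). For an odd prime $p$, the Jacobian of $y^2=x^p+1$ is geometrically simple of dimension $(p-1)/2$, with endomorphism ring $\Z[\zeta_p]$ of discriminant $\pm p^{p-2}$. Thus $\delta(A)$ can be as large as $(2+o(1))g$ already over $\Q$.

In the other direction, the constants of \cite{Tsi18} and \cite{OS18} depend on $g$ in an unspecified way, and two steps of the argument are very costly in large dimension. The first is the period theorem of Masser and W\"ustholz \cite{MW93}. In the explicit version of Gaudron and R\'emond \cite[Th\'eor\`eme 1.2]{GR14} (see also \cite{GR23}) its constant is $195g^{2g+9}$. The second is the passage from the average height of the CM types of $K$ to the height of one of them, which loses a factor $2^g$. With these losses one can hope at best for $\delta(A)\leq g^{O(g)}$, that is, for $\log\Delta(g,d)\ll_d g^2\log g$. We are not aware of any better upper bound. Our main result gives a polynomial bound for $\delta(A)$.

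\begin{theorem}\label{theorem: main}
Let $A$ be a geometrically simple CM abelian variety of dimension $g$ over a number field of degree $d$, and let $K=\End(A_\Qbar)\otimes\Q$. For every $\eps>0$:
\begin{enumerate}[i)]
\item We have $\delta(A)\ll_{d,\eps} g^{d+5+\eps}$.
\item If $K/\Q$ is Galois, which is automatic for $d=1$, then $\delta(A)\ll_\eps (g^5d)^{1+\eps}$.
\end{enumerate}
\end{theorem}

The theorem is unconditional. Together with the example above, it gives the order of magnitude of $\log\Delta(g,d)$.

\begin{corollary}\label{corollary: main}
\begin{enumerate}[i)]
\item For fixed $d$ and $g\to\infty$, we have
$$
(2+o(1))\,g\log g\leq \log\Delta(g,d)\leq (2d+10+o(1))\,g\log g\,.
$$
For $d=1$ the constant $2d+10$ can be replaced by $10$.
\item If $A$ is as in Theorem~\ref{theorem: main} and is defined over $\Q$, then the product of the primes ramified in $K$ is $O_\eps(g^{10+\eps})$. If moreover $K$ is abelian, then it is contained in $\Q(\zeta_f)$ for some $f\ll_\eps g^{10+\eps}$.
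\end{enumerate}
\end{corollary}

We follow the strategy of \cite{Tsi18}, which plays a transcendence estimate against an upper bound for the Faltings height $h(A)$. The main new ingredient is the following period theorem, in which no complex multiplication is assumed.

\begin{theorem}\label{theorem: period}
Let $A$ be a geometrically simple abelian variety of dimension $g$ over a number field $k\subseteq\C$. Let $L$ be an ample line bundle on $A_\Qbar$ whose polarization is defined over $k$. Then every nonzero period $\omega$ of $A(\C)$ satisfies
$$
\frac{\chi(L)^{1/g}}{\|\omega\|_L^2}\ll g\,[k:\Q]\,\max\{h(A),\,g\log 2g\}\,,
$$
with an absolute implied constant.
\end{theorem}

We prove Theorem~\ref{theorem: period} within Bost's slope method \cite{Bos96}, and Section~\ref{section: jets} contains the necessary estimates. It is customary in that method to choose enough jets for the evaluation map on sections to be injective, which requires a zero estimate. We instead take so few jets that the map is \emph{surjective}. On a simple abelian variety, Nakamaye's bound for the Seshadri constant \cite{Nak96} guarantees this at the cost of a factor $g$ in the order of the jets. The resulting quotient of the space of sections is then controlled by Bost's semistability theorem.

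In Section~\ref{section: heights} we bound the height of an individual CM type. By a theorem of Colmez the height is a quadratic function of the type, and we use this to lower the loss from $2^g$ to $g+1$. The two parts are combined in Section~\ref{section: main proofs}, which ends with a discussion of what remains open.

\subsection*{Notations and terminology}
Implied constants are absolute unless a subscript says otherwise. For a number field $E$ we denote by $D_E$ the absolute value of its discriminant and by $\cO_E$ its ring of integers. The stable Faltings height is written $h(A)$. Its usual normalizations differ by $O(g)$, which will never matter. Arakelov degrees $\adeg$ and slopes are divided by the degree of the base field.

For an ample line bundle $L$ we put $\chi(L)=h^0(L)=(L^g)/g!$. Over $\C$ we write $H$ for its Riemann form, a Hermitian form on the tangent space, and $\|z\|^2=\|z\|_L^2=H(z,z)$. The period lattice has covolume $\chi(L)$ for this metric.

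\section{Jets and periods of simple abelian varieties}\label{section: jets}

In this section we attach a determinant to the jets at the origin of the sections of $L^n$. We bound it from below arithmetically and from above analytically.

\subsection{Seshadri constants}

The Seshadri constant $s(L)$ of an ample line bundle on a complex abelian variety $A$ is the infimum of $(L\cdot C)/\mult_0C$ over the irreducible curves $C$ through the origin. The next bound is essentially due to Nakamaye \cite{Nak96} and rests on the differentiation technique of \cite{EKL95}. We include the short proof.

\begin{lemma}\label{lemma: seshadri}
If $A$ is simple of dimension $g$, then
$$
s(L)\geq (L^g)^{1/g}/g>\chi(L)^{1/g}/e\,.
$$
\end{lemma}

\begin{proof}
The second inequality follows from $g!>(g/e)^g$. If the first fails, there are a rational number $\alpha<(L^g)^{1/g}/g$ and an irreducible curve $C\ni0$ with $(L\cdot C)<\alpha\mult_0C$. Take $n$ large with $m=\alpha n\in\Z$. Counting dimensions gives a nonzero section $u$ of $L^n$ with $\ord_0u\geq gm$.

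We claim that if $j\geq0$ and $\ord_xu\geq(j+1)m$, then $u$ has order greater than $jm$ at every point of $x+C$. Let $t$ be the order of $u$ at a general point of $x+C$, and suppose that $t\leq jm$. All derivatives of $u$ of order less than $t$ vanish on $x+C$. Hence each translation invariant derivative of order $t$, computed in local trivializations, defines a section of $L^n|_{x+C}$. One of these sections is nonzero. Near $x$ it is the restriction of a function vanishing to order at least $(j+1)m-t\geq m$. Therefore $n(L\cdot C)\geq m\mult_0C$, contrary to the choice of $C$.

Applying the claim for $j=g-1,\dots,0$, we find that $u$ vanishes on the sum of $g$ copies of $C$. A proper irreducible closed subvariety $W$ of $A$ has finite stabilizer, because $A$ is simple, and so $\dim(W+C)>\dim W$. The sum of $g$ copies of $C$ is thus all of $A$. This contradicts $u\neq0$.
\end{proof}

\subsection{The jet determinant}

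For the rest of this section, let $A$, $k$, and $L$ be as in Theorem~\ref{theorem: period}. Only the polarization of $L$ matters, so we may assume that $L$ is symmetric. We use the following result on Moret-Bailly models.

\begin{theorem}[{Bost, \cite[\S4]{Bos96}}]\label{theorem: Bost}
For every $n\geq1$ there exist a finite extension $k_n/k$, a smooth group scheme $\cA$ over $\cO_{k_n}$ with generic fibre $A_{k_n}$ and semiabelian identity component, and a Hermitian line bundle $\cL$ on $\cA$ extending $L^n$, with the following properties.
\begin{enumerate}[i)]
\item The metrics of $\cL$ have translation invariant curvature, and the restriction of $\cL$ to the zero section is the trivial Hermitian line bundle.
\item The module $E_n=H^0(\cA,\cL)$, with the $L^2$-norms for the Haar probability measures, is a semistable Hermitian vector bundle of rank $\chi(L^n)$ and slope $\frac14\log\chi(L^n)-\frac12h(A)+O(g)$.
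\end{enumerate}
\end{theorem}

From now on $n$ tends to infinity, and terms $o(1)$ may depend on $(A,L)$ and on the period under consideration. Put
$$
\kappa=\frac{\chi(L)^{1/g}}{e}\,,\qquad r=\sqrt{\frac{\kappa}{g+1}}\,,\qquad T=\lfloor\kappa n\rfloor\,.
$$
For $a\in\Z_{\geq0}^g$ write $|a|=a_1+\dots+a_g$, and let
$$
I=\{a\in\Z_{\geq0}^g : |a|<T\}\,,\qquad R=\#I\,,\qquad M=\sum_{a\in I}a_1\,.
$$
Adjoining the coordinate $T-1-|a|$ and using symmetry, we see that $M=R(T-1)/(g+1)$. Hence
\begin{equation}\label{equation: counts}
\sum_{a\in I}|a|=gM\,,\qquad Rnr^2=(1+o(1))M\,,\qquad R\log n=o(M)\,.
\end{equation}

Let $\sigma\colon k_n\to\C$ be an embedding. Choose coordinates $z_1,\dots,z_g$ on the tangent space of $A_\sigma$ that are orthonormal for $H$. The elements of $E_n\otimes_\sigma\C$ are then represented by entire functions $\theta$ such that, for every period $\lambda$,
\begin{equation}\label{equation: theta}
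\theta(z+\lambda)=\nu(\lambda)\,e^{\pi nH(z,\lambda)+\pi n\|\lambda\|^2/2}\,\theta(z)\,,\qquad |\nu(\lambda)|=1\,.
\end{equation}
The pointwise norm of $\theta$ is $|\theta(z)|e^{-\pi n\|z\|^2/2}$. The Taylor coefficients in $\theta=\sum c_a(\theta)z^a$ are linear forms on $E_n\otimes_\sigma\C$, and we set
$$
N_\sigma=\Big\|\bigwedge_{a\in I}c_a\Big\|\,.
$$
This number does not depend on the choice of orthonormal coordinates.

\begin{proposition}\label{proposition: slope}
For $n$ large enough, all the $N_\sigma$ are nonzero and
$$
0\leq h(A)+\frac12\log\chi(L)+O(g)+\frac1{[k_n:\Q]}\sum_\sigma\frac{\log N_\sigma}{M}\,.
$$
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the ideal of the zero section of $\cA$ and let $\Omega=\mathcal I/\mathcal I^2$. The module of jets $P=\cL/\mathcal I^T\cL$ is projective of rank $R$ over $\cO_{k_n}$. It has a filtration with graded pieces $\Sym^t\Omega$ for $0\leq t<T$, and thus $\det P\simeq(\det\Omega)^{\otimes M}$. Under this isomorphism, $\bigwedge_{a\in I}z^a$ corresponds at $\sigma$ to $(dz_1\wedge\dots\wedge dz_g)^{\otimes M}$, up to a scalar of modulus~$1$.

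We metrize $\det\Omega$ by giving $dz_1\wedge\dots\wedge dz_g$ norm $1$. The period lattice has covolume $\chi(L)$, so the Faltings norm of this form is $\chi(L)^{1/2}e^{O(g)}$. Therefore
$$
\adeg\det\Omega=h(A)+\tfrac12\log\chi(L)+O(g)\,.
$$

The Seshadri constant is the limit of $j_n/n$, where $j_n$ is the largest order of jets at the origin that $L^n$ separates \cite[Theorem 5.1.17]{Laz04}. Since $\kappa<s(L)$ by Lemma~\ref{lemma: seshadri}, the image $Q$ of $E_n\to P$ has rank $R$ for large $n$. Give $Q$ the quotient metrics. The slope of $E_n$ is positive for large $n$, and $E_n$ is semistable, so $\adeg Q\geq0$. Finally, the map $\det Q\to\det P$ is nonzero, is defined over $\cO_{k_n}$, and has norm $N_\sigma$ at $\sigma$. The product formula gives
$$
0\leq\adeg Q\leq M\,\adeg\det\Omega+\frac1{[k_n:\Q]}\sum_\sigma\log N_\sigma\,.\qedhere
$$
\end{proof}

\subsection{Archimedean estimates}

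We now show that a short period makes the determinant very small.

\begin{lemma}\label{lemma: archimedean}
Uniformly in $\sigma$, we have:
\begin{enumerate}[i)]
\item $M^{-1}\log N_\sigma\leq-g\log r+\pi g/2+o(1)$.
\item If $\omega$ is a nonzero period of $A_\sigma$ and $X=r^2/\|\omega\|^2$, then
$$
\frac{\log N_\sigma}{M}\leq-g\log r+\frac{\pi g}2+\frac{\pi X}4+\log\frac{\pi\sqrt X}{\sinh(\pi X/2)}+o(1)\,.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta$ have $L^2$-norm at most $1$. Apply the sub-mean value inequality to $w\mapsto\theta(z+w)e^{-\pi nH(w,z)}$ on the ball of radius $n^{-1/2}$. This gives
\begin{equation}\label{equation: growth}
|\theta(z)|\leq C_n\,e^{\pi n\|z\|^2/2}\,,\qquad C_n\ll_{A,L}n^{g/2}\,.
\end{equation}
The bound is uniform in $\sigma$, because the polarized torus $A_\sigma$ depends only on $\sigma|_k$.

Cauchy's inequality on the polydisc of radius $r$ yields $\|c_a\|\leq C_ne^{\pi ngr^2/2}r^{-|a|}$. Multiplying over $a\in I$ and using \eqref{equation: counts}, we obtain i).

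For ii), choose the coordinates so that $\omega=(\ell,0,\dots,0)$ with $\ell=\|\omega\|$. Write $z=(z_1,z')$ and
$$
f(z)=\theta(z)\,e^{-\pi nz_1^2/2}\,.
$$
The coefficients $c_a(f)$, for $a\in I$, are obtained from the $c_a(\theta)$ by a unipotent matrix. So we may compute $N_\sigma$ with the linear forms $\theta\mapsto c_a(f)$. By \eqref{equation: theta} and \eqref{equation: growth},
$$
f(z+\omega)=\nu(\omega)f(z)\,,\qquad |f(z)|\leq C_n\,e^{\pi n(\im z_1)^2+\pi n\|z'\|^2/2}\,.
$$
Expand $f=\sum_bf_b(z_1)z'^b$. Then $f_b(z_1+\ell)=\nu(\omega)f_b(z_1)$, and Cauchy's inequality in $z'$ gives
\begin{equation}\label{equation: fb}
|f_b(z_1)|\leq C_n\,e^{\pi n(\im z_1)^2+\pi n(g-1)r^2/2}\,r^{-|b|}\,.
\end{equation}

Order $I$ in such a way that $(i,b)$ precedes $(t,b)$ whenever $i<t$. By Gram--Schmidt orthogonalization, $N_\sigma$ is the product of the norms of our linear forms, each restricted to the common kernel of the preceding ones.

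Let $a=(t,b)$, and suppose that $\theta$ lies in that common kernel. Then $f_b$ vanishes to order at least $t$ at $0$, and hence at every point of $\ell\Z$. The function
$$
\varphi(z_1)=\frac{f_b(z_1)}{\sin(\pi z_1/\ell)^t}
$$
is therefore entire. Its modulus has period $\ell$, and $\varphi(0)=(\ell/\pi)^tc_a(f)$. We apply the maximum principle on the strip $|\im z_1|\leq Y$, where $Y=r^2/2\ell$. On its boundary,
$$
|\sin(\pi z_1/\ell)|\geq\sinh(\pi Y/\ell)=\sinh(\pi X/2)\,.
$$
Since $Y^2=r^2X/4$ and $1/\ell=\sqrt X/r$, it follows from \eqref{equation: fb} that
$$
|c_a(f)|\leq C_n\,e^{\pi nr^2(X/4+g/2)}\,r^{-|a|}\left(\frac{\pi\sqrt X}{\sinh(\pi X/2)}\right)^{a_1}.
$$
Taking the product over $a\in I$ and using \eqref{equation: counts} once more, we obtain ii).
\end{proof}

\section{Faltings heights of CM types}\label{section: heights}

Throughout this section, $K$ is a CM field of degree $2g$, with maximal totally real subfield $F$ and Galois closure $\tilde K\subseteq\C$. We denote by $\psi$ the quadratic character of $K/F$. Our aim is an upper bound for the height of each CM type of $K$ that is polynomial in $g$.

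\subsection{Individual and average heights}

We collect the results that we need.

\begin{theorem}\label{theorem: heights}
\begin{enumerate}[i)]
\item \emph{(Colmez, \cite[Th\'eor\`emes 0.3 and II.2.10]{Col93})} The Faltings height of an abelian variety with CM by $\cO_K$ and type $\Phi$ depends only on $\Phi$. Call it $h(\Phi)$. There is a function $b\colon\Gal(\tilde K/\Q)\to\R$, independent of $\Phi$, such that
$$
h(\Phi)=\sum_\gamma b(\gamma)\,\#(\Phi\cap\gamma\Phi)\,.
$$
\item \emph{(\cite{AGHM18}, \cite{YZ18})} The mean $\bar h$ of $h(\Phi)$ over the $2^g$ CM types of $K$ is
$$
\bar h=-\frac12\frac{L'(0,\psi)}{L(0,\psi)}-\frac14\log\frac{D_K}{D_F}+O(g)\,.
$$
\item \emph{(Bost, see the appendix of \cite{GR14})} There is an absolute constant $c_0>0$ such that $h(B)\geq-c_0\dim B$ for every abelian variety $B$ over $\Qbar$.
\end{enumerate}
\end{theorem}

In i) we have restated the fact that the height is a linear function of the class function obtained by averaging $\gamma\mapsto\#(\Phi\cap\gamma\Phi)$ over conjugacy classes.

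\begin{lemma}\label{lemma: individual}
Every CM type $\Phi$ of $K$ satisfies $h(\Phi)+c_0g\leq(g+1)(\bar h+c_0g)$.
\end{lemma}

\begin{proof}
We may assume that $g\geq2$. Identify the CM types with the vectors $x\in\{\pm1\}^g$, with one sign for each pair of complex conjugate embeddings, and put $q(x)=h(x)+c_0g$. By parts i) and iii) of Theorem~\ref{theorem: heights}, $q$ is a polynomial of degree at most $2$ that is nonnegative on $\{\pm1\}^g$. It is even, because complex conjugation is central in $\Gal(\tilde K/\Q)$. Hence
$$
q(x)=\bar q+\sum_{i<j}q_{ij}x_ix_j\,,\qquad \bar q=\bar h+c_0g\geq0\,.
$$
Let $y$ be uniformly distributed among the vectors of $\{\pm1\}^g$ with $|y_1+\dots+y_g|\leq1$. Expanding $(y_1+\dots+y_g)^2$, we see that for $i\neq j$ the mean of $y_iy_j$ is $-1/g'$, where $g'=g-1$ if $g$ is even and $g'=g$ if $g$ is odd. The mean of $q(x_1y_1,\dots,x_gy_g)$ is therefore $\bar q-(q(x)-\bar q)/g'$. As this is nonnegative, $q(x)\leq(g'+1)\bar q$.
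\end{proof}

\subsection{The contribution of the zeros}

We use two results of Stark \cite[Lemma 3 and Theorem 3]{Sta74}.
\begin{enumerate}[(S1)]
\item For a number field $E\neq\Q$, the function $\zeta_E$ has at most one zero, counted with multiplicity, in the region $\re s\geq1-(4\log D_E)^{-1}$, $|\im s|\leq(4\log D_E)^{-1}$. Such a zero is real.
\item If $E/\Q$ is Galois and $\beta\in(0,1)$ is a simple zero of $\zeta_E$, then there is a quadratic field $E_0\subseteq E$ such that, for every subfield $E'\subseteq E$, one has $\zeta_{E'}(\beta)=0$ if and only if $E_0\subseteq E'$.
\end{enumerate}

\begin{proposition}\label{proposition: height}
For every CM type $\Phi$ of $K$ and every $\eps>0$,
$$
h(\Phi)\ll_\eps g\left(\log D_{\tilde K}+D_K^{\eps/2g}\right).
$$
\end{proposition}

\begin{proof}
Put $\mathcal D=\log D_K$. Minkowski's bound gives $g\ll\mathcal D$. By Lemma~\ref{lemma: individual}, it is enough to show that $\bar h\ll_\eps\log D_{\tilde K}+D_K^{\eps/2g}$.

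The completed function
$$
L^*(s)=(D_K/D_F)^{s/2}\,\Gamma_\R(s+1)^g\,L(s,\psi)
$$
is entire and satisfies $L^*(s)=L^*(1-s)$. By Theorem~\ref{theorem: heights} ii) and the Hadamard factorization,
\begin{equation}\label{equation: zeros}
\bar h=\frac12\frac{(L^*)'(1)}{L^*(1)}+O(g)\leq\frac12\sum_\rho\re\frac1{1-\rho}+O(g)\,.
\end{equation}
Here $\rho$ runs over the nontrivial zeros of $\zeta_K=\zeta_F\,L(\cdot,\psi)$. These include the zeros of $L^*$, and all the terms of the sum are positive.

Let $s=1+1/\mathcal D$. Since $\zeta_K'(s)/\zeta_K(s)<0$, the Hadamard factorization of $\zeta_K$ gives
$$
\sum_\rho\re\frac1{s-\rho}\leq\frac1s+\frac1{s-1}+\frac{\mathcal D}2+O(g)\ll\mathcal D\,.
$$
If $|1-\rho|\geq1/(4\mathcal D)$, then $|s-\rho|\leq5|1-\rho|$, and so $\re\,(1-\rho)^{-1}\leq25\re\,(s-\rho)^{-1}$. These zeros thus contribute $O(\mathcal D)$ to \eqref{equation: zeros}.

By (S1), at most one real zero $\beta$ remains, and we have to bound $(1-\beta)^{-1}$. We may assume that $(1-\beta)^{-1}>4\log D_{\tilde K}$. The quotient $\zeta_{\tilde K}/\zeta_K$ is entire by the Aramata--Brauer theorem. Hence $\beta$ is a zero of $\zeta_{\tilde K}$, and it is simple by (S1). By (S2), it is a zero of $\zeta_{E_0}$ for a quadratic field $E_0\subseteq K$. As $D_{E_0}\leq D_K^{1/g}$, Siegel's theorem gives $(1-\beta)^{-1}\ll_\eps D_K^{\eps/2g}$.
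\end{proof}

\section{Proof of the main theorems}\label{section: main proofs}

\subsubsection*{Proof of Theorem~\ref{theorem: period}}
Keep the notation of Section~\ref{section: jets}, and let $X=r^2/\|\omega\|_L^2$. Then
$$
\frac{\chi(L)^{1/g}}{\|\omega\|_L^2}=e(g+1)X\,,
$$
so we must show that $X\ll[k:\Q]\max\{h(A),g\log2g\}$. We may assume that $X\geq1$, in which case
$$
\frac{\pi X}4+\log\frac{\pi\sqrt X}{\sinh(\pi X/2)}\leq-\frac X2+O(1)\,.
$$
A proportion $1/[k:\Q]$ of the embeddings of $k_n$ extend the given embedding of $k$. At each of them the polarized torus is $A(\C)$, so part ii) of Lemma~\ref{lemma: archimedean} applies with the period $\omega$. At the others we use part i). Substituting in Proposition~\ref{proposition: slope} and letting $n\to\infty$, we get
$$
\frac{X/2-O(1)}{[k:\Q]}\leq h(A)+\frac12\log\chi(L)-g\log r+O(g)\,.
$$
By the definition of $r$, we have $\frac12\log\chi(L)-g\log r=\frac g2\log(e(g+1))$. The theorem follows. \qed

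\medskip

The next lemma replaces a CM abelian variety by an isogenous one with a visibly short period. The passage to a power of $A$ is modelled on \cite{MW94}.

\begin{lemma}\label{lemma: short period}
Let $A$ be a geometrically simple CM abelian variety of dimension $g$ over a number field $k'\subseteq\C$, all of whose endomorphisms are defined over $k'$. Let $(K,\Phi)$ be its CM type and let $\delta=\delta(A)$. Then
$$
\delta\ll g^2\,[k':\Q]\,\max\{h(\Phi)+g\log\delta,\ g\log2g\}\,.
$$
\end{lemma}

\begin{proof}
Write $\cO=\End(A_\Qbar)$ and $A(\C)=V/\Lambda$, where $V=K\otimes\R$ is identified with $\C^g$ by means of $\Phi$, and $\Lambda$ is a lattice in $K$. Then $\cO=\{x\in K:x\Lambda\subseteq\Lambda\}$. After scaling we may assume that $\Lambda\subseteq\cO$.

Let $\lambda_1,\dots,\lambda_{2g}$ be a basis of $\Lambda$, and let $B$ be the image of
$$
A\longrightarrow A^{2g}\,,\qquad x\longmapsto(\lambda_1x,\dots,\lambda_{2g}x)\,.
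$$
The variety $B$ is defined over $k'$ and is $k'$-isogenous to $A$. Its period lattice is $\{x\in V:x\lambda_i\in\Lambda\text{ for all }i\}=\cO$, so that $B(\C)=V/\cO$. All endomorphisms of $B$ are defined over $k'$, and hence so are all its polarizations.

The isogeny $V/\cO\to V/\cO_K$ has degree $[\cO_K:\cO]\leq|\disc\cO|^{1/2}=\delta^g$. An isogeny changes the Faltings height by at most half the logarithm of its degree. Thus $h(B)\leq h(\Phi)+g\log\delta$.

Let $\xi\in K$ be totally imaginary, with the signs prescribed by $\Phi$. A positive integer multiple of $\Tr_{K/\Q}(\xi x\bar y)$ is then the alternating form of a polarization of $B$ (see \cite[\S6.2]{Shi98}). Absorb that integer in $\xi$ and let $L$ be a corresponding line bundle. We have
$$
\|x\|_L^2=2\sum_{\tau\in\Phi}|\tau\xi|\,|\tau x|^2\,,\qquad \chi(L)=|\disc\cO|^{1/2}\prod_{\tau\in\Phi}|\tau\xi|\,.
$$
By weak approximation, we can choose $\xi$ so that all the ratios $|\tau\xi|/|\tau'\xi|$ are at most $2$. The period $1\in\cO$ then satisfies $\chi(L)^{1/g}/\|1\|_L^2\geq\delta/4g$. It remains to apply Theorem~\ref{theorem: period} to $B$.
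\end{proof}

\subsubsection*{Proof of Theorem~\ref{theorem: main}}
Let $k\subseteq\C$ be the field of definition of $A$, and let $k'$ be the smallest extension of $k$ over which all endomorphisms are defined. The extension $k'/k$ is Galois and its group embeds in $\Aut(K)$. Hence $[k':\Q]\leq2gd$.

Put $\delta=\delta(A)$, and note that $D_K\leq\delta^{2g}$ and $g\ll\log D_{\tilde K}$. Lemma~\ref{lemma: short period} and Proposition~\ref{proposition: height} give
\begin{equation}\label{equation: final}
\delta\ll_\eps g^4d\left(\log D_{\tilde K}+\delta^\eps\right).
\end{equation}
If $K/\Q$ is Galois, then $\log D_{\tilde K}\leq2g\log\delta$. So \eqref{equation: final} yields $\delta^{1-\eps}\ll_\eps g^5d$, which is the bound in ii) after renaming $\eps$.

To treat the general case, we bound the degree of $\tilde K$. Since $K$ acts on the tangent space of $A$ over $k'$, every automorphism of $\C$ fixing $k'$ stabilizes the CM type $\Phi$. Suppose that $\gamma\in\Aut(\C)$ fixes the Galois closure of $k'$. Then $\gamma$ stabilizes every Galois conjugate of $\Phi$. For each embedding $\tau$ of $K$, it follows that $\tau$ and $\gamma\tau$ belong to the same conjugates of $\Phi$. As $A$ is geometrically simple, $\Phi$ is primitive, and this forces $\gamma\tau=\tau$ (see \cite[\S8.2]{Shi98}).

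Thus $\tilde K$ is contained in the Galois closure of $k'$, whose group embeds in the wreath product $\Gal(k'/k)\wr S_d$. We deduce that
$$
[\tilde K:\Q]\leq d!\,(2g)^d\,.
$$
For $d=1$ this shows that $K$ is Galois, which completes the proof of ii).

The root discriminant of a compositum is at most the product of the root discriminants of its factors. Applying this to the $2g$ conjugates of $K$, we obtain
$$
\log D_{\tilde K}\leq[\tilde K:\Q]\log D_K\ll_d g^{d+1}\log\delta\,.
$$
Now \eqref{equation: final} gives $\delta^{1-\eps}\ll_{d,\eps}g^{d+5}$, and i) follows. \qed

\begin{remark}
Siegel's theorem, at the end of the proof of Proposition~\ref{proposition: height}, is the only ineffective step. The recently announced absence of Landau--Siegel zeros (see \cite{Gra26}) is not used here. With an effective zero-free interval in place of Siegel's theorem, the same proof gives the effective bound $\delta(A)\ll g^5d\log(2gd)$ in case ii).
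\end{remark}

\subsubsection*{Proof of Corollary~\ref{corollary: main}}
The upper bounds in i) follow from Theorem~\ref{theorem: main}, since $\log|\disc\End(A_\Qbar)|=2\dim A\cdot\log\delta(A)$. For the lower bound, take the Jacobian of $y^2=x^p+1$, where $p$ is the largest prime not exceeding $2g+1$. By the prime number theorem, $(p-2)\log p=(2+o(1))g\log g$.

In the situation of ii), the field $K$ is Galois and $D_K^{1/g}\leq\delta(A)^2\ll_\eps g^{10+\eps}$. If $p$ ramifies in $K$ with index $e_p\geq2$, then its exponent in $D_K$ is at least $2g(1-1/e_p)\geq g$. So the product of the ramified primes is at most $D_K^{1/g}$.

Suppose finally that $K$ is abelian of conductor $f$, and let $p^a$ be the exact power of a prime $p\mid f$ dividing $f$. The characters of $\Gal(K/\Q)$ whose conductor is not divisible by $p^a$ form a proper subgroup. Hence at least $g$ characters have conductor divisible by $p^a$. The conductor-discriminant formula shows that $f^g$ divides $D_K$, and so $f\leq D_K^{1/g}$. \qed

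\subsubsection*{An open problem}

Theorem~\ref{theorem: main} has two limitations. It does not cover CM abelian varieties that are not geometrically simple, and we do not expect its exponents to be optimal. The dependence of the exponent on $d$ enters only through the possible exceptional zero of $\zeta_K$. The curves $y^2=x^p+1$ suggest the following.

\begin{question}
Does every geometrically simple CM abelian variety $A$ of dimension $g$ over a number field of degree $d$ satisfy $\delta(A)\ll_{d,\eps}g^{1+\eps}$? Equivalently, is $\log\Delta(g,d)$ asymptotic to $2g\log g$ for fixed $d$?
\end{question}

\end{document}
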